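\documentclass[leqno,a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{df}[thm]{\bf Definition}
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{rem}[thm]{\bf Remark}
\newtheorem{ex}[thm]{\bf Example}
\newcommand{\pf}{\noindent{\bfseries Proof. }}
\newcommand{\B}{{\bf B}}
\newcommand{\A}{{\bf A}}
\newcommand{\M}{{\bf M}}
\newcommand{\bi}{{\bf i}}
\newcommand{\bj}{{\bf j}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\hk}{\widehat{\kappa}}
\newcommand{\wt}{{\rm wt}}
\newcommand{\ch}{{\rm ch}\,}
\newcommand{\hgt}{{\rm ht}}
\numberwithin{equation}{section}

\begin{document}
\title[Crystal graphs and branching rules]
{Crystal graphs for symmetric pairs and branching rules}
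\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a cancellation-free branching rule, in terms of
Lakshmibai--Seshadri paths, for every symmetric pair $(G,K)$ and all
highest weights. It comes from a Cauchy type decomposition, which also
gives a cancellation-free form of Blattner's formula for all discrete
series of the linear groups of Hermitian type.
\end{abstract}

\section{introduction}
Let $G$ be a simply connected semisimple group over $\C$, and let $K$
be the group of fixed points of an involution $\theta$ of $G$. An
irreducible $G$-module $V(\lambda)$ restricts to a sum of irreducible
$K$-modules;
\begin{equation}\label{branching}
V(\lambda)|_K=\bigoplus_{E}E^{\oplus[V(\lambda):E]}.
\end{equation}
Kostant's formula gives these multiplicities as alternating sums over
the Weyl group (see \cite[Ch.~IX]{Kn}). It is a classical problem to
express them as the cardinalities of explicit combinatorial sets.

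Such rules have been found one family at a time. Littelmann's paths
\cite{Li} cover diagonal subgroups and Levi subgroups. Rules for
$(GL_{2n},Sp_{2n})$ are due to Sundaram \cite{Su} and, in terms of
paths, to Schumann and Torres \cite{ST}. For the classical pairs there
are formulas in a stable range \cite{HTW}, which have been extended
beyond that range by Kwon \cite{Kw2} and by Jang and Kwon \cite{JK}.
To our knowledge, no rule was known for a general symmetric pair, for
instance for $E_8\supset D_8$, $E_7\supset A_7$ or $E_6\supset C_4$.

In this paper we solve the problem for all symmetric pairs at once.
Given $E$, one can choose a $\theta$-stable Borel subgroup $B$ of $G$
and a dominant weight $\mu$ of $G$ which restricts to the highest
weight of $E$. We define a set of weights $\cA$, depending only on
$\theta$ and $B$, by an elementary recursion on the root system
(Definition \ref{defA}). Its intersection with each closed Weyl chamber
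is cut out by a lattice. Let $\M$ be the set of Lakshmibai--Seshadri
paths, of all shapes, whose initial direction belongs to $\cA$. Then
\begin{equation}\label{main1}
[V(\lambda):E]=\bigl|\{\,\eta\in\M\,|\,\text{$\mu+\eta(t)$ is dominant
for all $t$, and $\mu+\eta(1)=\lambda$}\,\}\bigr|
\end{equation}
(Theorem \ref{rule}). No condition on the rank or the weights is
imposed.

Our decomposition is analogous to one of Kwon \cite{Kw1}. He regards the monomials of a
symmetric algebra, which in his case are matrices or symmetric
matrices, as a crystal graph. He then proves that this graph has a
multiplicity-free Cauchy decomposition, and describes it through its
highest weight elements. We study the symmetric algebra
of $\fq=\mathfrak u\cap\fp$, where $\mathfrak u$ is the nilradical of
${\rm Lie}\,B$ and $\fp$ is the $(-1)$-eigenspace of $\theta$. For
$(SL_n,SO_n)$, the space $\fq$ consists of the symmetric matrices
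supported on a staircase. As $\fq$ is not a $G$-module, connected
crystals have to be replaced by Demazure atoms $\A(a)$. When $G$ and
$K$ have the same rank, the decomposition reads
\begin{equation}\label{main2}
\ch S(\fq)=\sum_{a\in\cA}\ch\A(a)=\ch\M
\end{equation}
(see Theorem \ref{Cauchy} for the general case), and \eqref{main1}
counts highest weight elements in $\mu\otimes\M$.

For $(GL_n\times GL_n,GL_n)$ the decomposition is a form of Lascoux's
non-symmetric Cauchy identity \cite{La}. Related identities are in
\cite{CK,FKM,FL}, and Proposition \ref{zeroone} below is close in spirit
to the vanishing integrals of Rains and Vazirani \cite{RV}. Crystals of
matrices have also been used recently to compute multiplicities for
quiver loci \cite{CHY}. Having no Knuth correspondence in general type,
we find the summands geometrically. We use the varieties of Barbasch
and Evens \cite{BE} (cf.~\cite{Br}), the monoid action of Richardson
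and Springer \cite{RS}, and Teleman's quantization theorem \cite{Te}.

The same set $\cA$ controls an infinite dimensional branching problem.
The multiplicities of $K$-types in a discrete series representation are
given by Blattner's formula \cite{HS}, which is again an alternating
sum. For holomorphic discrete series a positive rule follows from
Schmid's theorem \cite{Sc}. We obtain one for every discrete series of a
simple linear group of Hermitian type, including $E_{6(-14)}$ and
$E_{7(-25)}$ (Theorem \ref{Blattner}). Discrete series of the other real
forms are not treated here.

Section 2 collects what we need on paths and Demazure crystals. In
Section 3 we define $\M$ and prove the Cauchy decomposition. The
branching rule is derived in Section 4, and discrete series are the
subject of Section 5.

\section{Crystal graphs of paths}
In Sections 2 and 3, $G$ may be any connected reductive group over $\C$.

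\subsection{Definitions}
Fix a maximal torus $T$ in a Borel subgroup $B$ of $G$. Let $P$ be the
character lattice of $T$, $P^+$ the set of dominant weights, and $W$ the
Weyl group with longest element $w_0$. The simple roots, coroots and
reflections are $\alpha_i,h_i,s_i$ $(i\in I)$. We write $\chi_\nu$ for
the character of $V(\nu)$, and $\chi_\nu^*$ for that of its dual.

For $\nu\in P^+$, let $\B(\nu)$ be the crystal of {\it
Lakshmibai--Seshadri paths} of shape $\nu$, with root operators
$e_i,f_i$ \cite{Li}. Its elements are certain piecewise linear maps
$\eta:[0,1]\to P\otimes\mathbb R$ with $\eta(0)=0$, whose velocities lie
in $W\nu$. We put $\wt(\eta)=\eta(1)$, and call the first velocity
$\iota(\eta)\in W\nu$ the {\it initial direction}. Tensor product is
concatenation of paths, and $\mu\in P^+$ also denotes the straight path
$t\mapsto t\mu$. We call $\eta$ {\it $\mu$-dominant} if $\mu+\eta(t)$
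is dominant for all $t$. This means that $\mu\otimes\eta$ is a highest
weight element.

\begin{df}{\rm Let $a=w\nu$ with $w\in W$ and $\nu\in P^+$. The {\it
Demazure crystal} and the {\it atom} of lowest weight $a$ are
$$\B_w(\nu)=\{\,\eta\in\B(\nu)\,|\,\iota(\eta)=u\nu\text{ for some }
u\leq w\,\},\qquad
\A(a)=\{\,\eta\in\B(\nu)\,|\,\iota(\eta)=a\,\}.$$
Their characters are denoted by $\kappa_a$ and $\hk_a$.}
\end{df}

Every weight of $\B_w(\nu)$ lies in $a+\sum_i\Z_{\geq0}\alpha_i$, and
$a$ is a weight of $\A(a)$. Both $\{\kappa_a\}$ and $\{\hk_a\}$ are
bases of $\Z[P]$. Let
$\pi_if=(f-e^{-\alpha_i}s_if)/(1-e^{-\alpha_i})$ be the Demazure
operator, and define $\pi_w$ by a reduced word. The Demazure character
formula says that $\kappa_{w\nu}=\pi_we^\nu$. In terms of atoms, it is
\begin{equation}\label{piatom}
\pi_i\hk_a=
\begin{cases}
\hk_a+\hk_{s_ia}, & \text{if $\langle h_i,a\rangle>0$},\\
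\hk_a, & \text{if $\langle h_i,a\rangle=0$},\\
0, & \text{if $\langle h_i,a\rangle<0$}.
\end{cases}
\end{equation}
A subset of a crystal is a {\it sum of Demazure crystals} if its
intersection with each connected component is empty or a Demazure
crystal. We call the non-empty intersections its {\it components}.

\begin{thm}[\cite{Li} for (1), and \cite{Jo,Ko,LLM} for (2)]
\label{known}
Let $\mu,\nu\in P^+$ and $w\in W$.
\begin{itemize}
\item[(1)] If $\eta\in\B(\nu)$ and $e_i\eta\neq0$, then
$\iota(e_i\eta)$ is $\iota(\eta)$ or $s_i\iota(\eta)$. It is
$\iota(\eta)$ whenever $e_i^2\eta\neq0$.
\item[(2)] The subsets $\mu\otimes\B_w(\nu)$ and
$\B_w(\mu)\otimes\B(\nu)$ of $\B(\mu)\otimes\B(\nu)$ are sums of
Demazure crystals.\qed
\end{itemize}
\end{thm}

Apply $\pi_{w_0}$ to the character of $\mu\otimes\B_w(\nu)$. Each
component contributes the irreducible character with the same highest
weight. By induction on the Bruhat order, we get
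\begin{equation}\label{LR}
\pi_{w_0}(e^\mu\hk_a)=\sum_{\substack{\eta\in\A(a)\\
\eta\,:\,\mu\text{-dominant}}}\chi_{\mu+\wt(\eta)}
\qquad(\mu\in P^+,\ a\in P).
\end{equation}

\subsection{Duality}
Put $\Delta=\prod_{\alpha>0}(1-e^\alpha)$. For $f,g\in\Z[P]$, let
$(f,g)$ be the constant term of $fg\Delta$. By Weyl's character formula,
$(f,\chi_\lambda^*)$ is the coefficient of $\chi_\lambda$ in
$\pi_{w_0}f$. Each $\pi_i$ is self-adjoint, because
$\pi_{w_0}(f\,\pi_ig)=\pi_{w_0}(\pi_if\,\pi_ig)$. The next lemma is
known (cf.~\cite{FL,vdK}), and we include a short proof.

\begin{lem}\label{duality}
For $a,b\in P$, we have $(\hk_a,\kappa_b)=\delta_{a,-b}$.
\end{lem}
\pf Suppose that $b$ is dominant. By \eqref{LR}, $(\hk_a,e^b)$ is the
number of $b$-dominant paths of weight $-b$ in $\A(a)$. The sum of these
numbers over $a\in W\nu$ is $\dim(V(b)\otimes V(\nu))^G$, which is $1$
if $-b\in W\nu$ and $0$ otherwise. The straight path to $-b$ is
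$b$-dominant, so it is the only such path.

Now assume the claim for $b$, and let $\langle h_i,b\rangle>0$. Then
$(\hk_a,\kappa_{s_ib})=(\pi_i\hk_a,\kappa_b)$ is the coefficient of
$\hk_{-b}$ in $\pi_i\hk_a$. This is $\delta_{a,-s_ib}$ by
\eqref{piatom}. \qed

\section{Symmetric pairs and Cauchy decomposition}
Let $\theta$ be an involution of $G$, let $K$ be the identity component
of $G^\theta$, and let $\mathfrak g=\mathfrak k\oplus\fp$ be the
eigenspace decomposition. We take $T$ and $B$ to be $\theta$-stable.
Then $T_K=T\cap K$ is a maximal torus of $K$, and $B_K=B\cap K$ is a
Borel subgroup. The objects of Section 2 for $K$ carry an index $K$. We
put $\fq=\mathfrak u\cap\fp$, where $\mathfrak u$ is the sum of the
positive root spaces. For $f\in\Z[P]$, we put
$$\Phi(f)=(f|_{T_K},1)_K.$$
Our aim is to compute $\Phi$ on the basis $\{\kappa_a\}$.

\subsection{The set $\M$}
Consider triples $(\tau,N,\Lambda)$, where $\tau$ is an involution of
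$P$ permuting the roots, $N$ is a set of roots fixed by $\tau$, and
$\Lambda$ is a sublattice of $P$. The {\it initial triple} is
$$\bigl(\,\theta,\ \{\,\beta\,|\,\mathfrak g_\beta\subset\fp\,\},\
\{\,\nu\in P\,|\,\theta\nu=-\nu\,\}\,\bigr).$$
For $i\in I$, write $\alpha=\alpha_i$ and $s=s_i$. The letter $i$
replaces $(\tau,N,\Lambda)$ by
\begin{itemize}
\item[(a)] $(s\tau s,\,sN,\,s\Lambda)$, \ if $\tau\alpha>0$ and
$\tau\alpha\neq\alpha$,
\item[(b)] $(s\tau,\,N',\,\Lambda+\Z\alpha)$, \ if $\alpha\in N$,
\item[(c)] $(\tau,\,N,\,\{\,\nu\in\Lambda\,|\,\langle h_i,\nu\rangle
\text{ is even}\,\})$, \ if $\tau\alpha=-\alpha$,
\item[(d)] $(\tau,N,\Lambda)$, \ otherwise.
\end{itemize}
Here $N'$ is the set of roots $\beta$ with $\tau\beta=\beta$ and
$\langle h_i,\beta\rangle=0$ for which exactly one of the conditions
``$\beta\in N$'' and ``$\alpha+\beta$ is a root'' holds. On the first
two entries, these are the usual cross actions and Cayley transforms
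(cf.~\cite[\S VI.7]{Kn}, \cite{RS}).

For a word $\bi=(i_1,\cdots,i_r)$, apply $i_1,\cdots,i_r$ to the
initial triple in this order. We denote the resulting lattice by
$\Lambda(\bi)$.

\begin{df}\label{defA}{\rm We set
$$\cA=\{\,-s_{i_1}\cdots s_{i_r}\nu\,|\,\text{$\bi$ is a reduced word,
and $\nu\in P^+\cap\Lambda(\bi)$}\,\},\qquad
\M=\bigsqcup_{a\in\cA}\A(a).$$}
\end{df}

Proposition \ref{zeroone} will show that any one expression of $a$ in
this form, with $\bi$ reduced and $\nu$ dominant, decides whether
$a\in\cA$. So the test takes at most $\ell(w_0)$ steps.

\begin{ex}\label{SL3}{\rm
Let $(G,K)=(SL_3,SO_3)$, with fundamental weights $\omega_1,\omega_2$.
Then $\theta$ exchanges $\alpha_1$ and $\alpha_2$, and initially
$N=\{\pm(\alpha_1+\alpha_2)\}$. The word $(1,2,1)$ uses the rules (a),
(b), (c) in turn. We find
\begin{gather*}
\Lambda(\emptyset)=\Z(\omega_1-\omega_2),\qquad\Lambda(1)=\Z\omega_1,
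\qquad\Lambda(2)=\Z\omega_2,\\
\Lambda(1,2)=\Z\omega_1+2\Z\omega_2,\qquad
\Lambda(2,1)=2\Z\omega_1+\Z\omega_2,\qquad\Lambda(1,2,1)=2P.
\end{gather*}}
\end{ex}

\subsection{Varieties of galleries}
For $x\in G/B$, let $B_x$ and $K_x$ be its stabilizers in $G$ and $K$.
The character group of $B_x$, or of a maximal torus in it, is
canonically identified with $P$. Let $L_\nu$ be the line bundle on $G/B$
on whose fiber at $x$ the group $B_x$ acts by $-\nu$. An {\it $i$-line}
is a fiber of the projection of $G/B$ associated with the minimal
parabolic subgroup of type $i$. For a word $\bi=(i_1,\cdots,i_r)$, set
$$Z_\bi=\{\,(x_0,\cdots,x_r)\,|\,x_0\in KB/B,\text{ and $x_{k-1},x_k$
lie on a common $i_k$-line for all $k$}\,\}$$
(cf.~\cite{BE}). This is a bundle of Bott--Samelson varieties over
$K/B_K$, so it is smooth, irreducible and projective. Let
$p:Z_\bi\to G/B$ be the projection to $x_r$. By Demazure's formula on
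the fibers and Bott's theorem on the base,
\begin{equation}\label{Euler}
\Phi(\pi_{i_1}\cdots\pi_{i_r}e^\nu)
=\sum_j(-1)^j\dim H^j(Z_\bi,p^*L_\nu)^K.
\end{equation}

Since $K$ has finitely many orbits on $G/B$ (see \cite{RS}), the image
of $p$ contains a dense open orbit $Kx$. Its preimage is
$K\times_{K_x}p^{-1}(x)$, which is smooth and irreducible. Hence
$p^{-1}(x)$ is smooth, and $K_x$ permutes its connected components
transitively. Let $F$ be one of them, and let $\Gamma\subset K_x$ be its
stabilizer. Then $\Gamma$ contains the identity component $K_x^0$, and
\begin{equation}\label{generic}
p^{-1}(Kx)=KF\simeq K\times_\Gamma F.
\end{equation}

\begin{lem}\label{fiber}
Let $(\tau,N,\Lambda)$ be the triple attached to $\bi$. We can choose
$x$, $F$ and a $\theta$-stable maximal torus $T_x\subset B_x$ so that
\begin{itemize}
\item[(1)] $\theta$ acts on the characters of $T_x$ by $\tau$, and $N$
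is the set of roots of $T_x$ whose root spaces lie in $\fp$,
\item[(2)] $F$ is unirational,
\item[(3)] $\Lambda$ is the set of characters of $B_x$ which are trivial
on $\Gamma$.
\end{itemize}
\end{lem}
\pf For the empty word, take $x=B$ and $T_x=T$. Then $F$ is a point and
$\Gamma=B_K$. Suppose that the lemma holds for $\bi$, and append a
letter $i$. Put $\alpha=\alpha_i$ and $s=s_i$. Let $C$ be the $i$-line
through $x$, let $K_C$ be its stabilizer in $K$, and let $H=K_C^0$.

The Lie algebra of $H$ is spanned by $({\rm Lie}\,T_x)^\theta$ and the
vectors $X+\theta X$, where $X$ is a root vector such that both $X$ and
$\theta X$ preserve $C$. Let $y$ be the second $T_x$-fixed point of $C$.
We read off the action of $H$ on $C$ in the four cases of Section 3.1;
\begin{itemize}
\item[(a)] $H$ fixes $x$, and a one-parameter subgroup of $H$ in the
unipotent radical of $B_x$ is transitive on $C\setminus\{x\}$,
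\item[(b)] $H$ fixes $x$ and $y$, and is transitive on their complement,
\item[(c)] $Hx$ is the complement of two points,
\item[(d)] $Hx$ is $C$ or $C\setminus\{y\}$.
\end{itemize}
We choose a point $x'$ in the open $H$-orbit of $C$ as follows. In (c)
and (d), we keep $x$ and $T_x$. In (a), we take $x'=y$ and keep $T_x$.
In (b), we move $x$ and $T_x$ by a Cayley transform $c$, that is, by an
element of the rank one subgroup $G_\alpha$ such that $c^{-1}\theta(c)$
represents $s$. If $\beta$ is orthogonal to $\alpha$, then
$c^{-1}\theta(c)$ acts on $\mathfrak g_\beta$ by $-1$ when
$\alpha+\beta$ is a root, and by $1$ otherwise. Thus (1) holds for $x'$
in every case, and $Kx'$ is dense in the image of the new projection.

The new fiber over $x'$ is $p^{-1}(C)$. It is smooth, and its components
are permuted transitively by $K_{x'}\subset K_C$. So the $K_C$-stable
open subset
$$p^{-1}(C\cap Kx)=K_CF\simeq K_C\times_\Gamma F$$
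is dense in it. Hence the closure $F'$ of $HF$ is a component, and its
stabilizer in $K_C$ is $H\Gamma$. The variety $F'$ is dominated by
$H\times F$, which proves (2). The stabilizer of $F'$ in $K_{x'}$ is
$\Gamma'=(H\Gamma)_{x'}$. It remains to find the characters which are
trivial on $\Gamma'$.\vskip 2mm

\textsc{Case} (a). Here $H\subset K_x^0\subset\Gamma$, so
$\Gamma'=\Gamma_y$. The group $\Gamma$ is the product of a unipotent
subgroup and $\Gamma'$. Therefore the same characters of $B_x$ are
trivial on $\Gamma$ and on $\Gamma'$. On $B_x\cap B_y$, the character
$\nu$ of $B_y$ agrees with the character $s\nu$ of $B_x$. So the new
lattice is $s\Lambda$.\vskip 2mm

\textsc{Case} (b). Again $H\subset\Gamma$. Since $\Gamma$ normalizes $H$
and fixes $x$, it also fixes $y$. It acts on
$C\setminus\{x,y\}\simeq\C^*$ through the surjective character
$\alpha|_\Gamma$, whose kernel is $\Gamma'$. As $\Gamma'$ acts trivially
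on $C$, it acts on all fibers of $L_\nu|_C$ by the same character. Hence
$\nu$ belongs to the new lattice if and only if $\nu|_\Gamma$ is a power
of $\alpha|_\Gamma$. This gives $\Lambda+\Z\alpha$.\vskip 2mm

\textsc{Case} (c). Here $\Gamma'=H_x\Gamma$. The one dimensional torus
$(G_\alpha^\theta)^0\subset H$ is transitive on $Hx$, and its stabilizer
at $x$ is generated by $h_i(-1)\in T_x$. This torus is also transitive
on the connected covering $H/H_x^0$ of $Hx$, since all of its orbits
there are open. So $H_x$ is generated by $H_x^0\subset\Gamma$ and
$h_i(-1)$. The new lattice consists of those $\nu\in\Lambda$ for which
$\langle h_i,\nu\rangle$ is even.\vskip 2mm

\textsc{Case} (d). The orbit $Hx$ is simply connected. So $H_x$ is
connected, and $\Gamma'=H_x\Gamma=\Gamma$. \qed

\begin{lem}\label{sections}
For $\nu\in P$, the space of $K$-invariant sections of $p^*L_\nu$ over
$KF$ has dimension $1$ if $\nu\in\Lambda(\bi)$, and is zero otherwise.
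If $\nu$ is dominant, these sections extend to $Z_\bi$.
\end{lem}
\pf A section is constant along the connected projective variety $F$.
So the first claim follows from \eqref{generic} and Lemma
\ref{fiber}(3).

Let $\nu\in P^+\cap\Lambda(\bi)$, and let $\sigma$ be a non-zero
invariant section over $KF$. Since $\Gamma$ contains $(T_x^\theta)^0$,
we have $\tau\nu=-\nu$. Hence the twist of $V(\nu)$ by $\theta$ is dual
to $V(\nu)$. In other words, $V(\nu)$ has a non-degenerate bilinear form
$b$ with $b(gv,\theta(g)v')=b(v,v')$. This form pairs the $T_x$-weight
$\gamma$ with $-\tau\gamma$, so $b(v,v)\neq0$ for a highest weight
vector $v$ of $B_x$. The quadratic form $b(v,v)$ therefore defines a
$K$-invariant section of $L_{2\nu}$ on $G/B$ which does not vanish at
$x$. By the first claim, its pull-back is a non-zero multiple of
$\sigma^2$. As $Z_\bi$ is normal, $\sigma$ has no poles. \qed

\subsection{Vanishing of invariant cohomology}
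We next show that only $H^0$ contributes to \eqref{Euler} when $\nu$ is
dominant.

\begin{lem}\label{vanishing}
Let $Z$ be a smooth irreducible projective $K$-variety, $V$ a
$K$-module, and $f:Z\to\PP(V)$ an equivariant morphism. Put
$L=f^*\cO(1)$. Suppose that there is a unirational subvariety
$F\subset Z$ such that $f(F)$ is a point and $KF$ is dense in $Z$. Then
$H^j(Z,L)^K=0$ for all $j>0$.
\end{lem}
\pf Choose a very ample $K$-linearized line bundle $A$ on $Z$. Replace
$Z$ and $F$ by their products with $\PP(H^0(Z,A))$, and $A$ by
$A\boxtimes\cO(1)$. This changes neither the hypothesis nor the
cohomology of $L$. So we may assume that $A$ has a non-zero invariant
section. Let $U$ be the semistable locus of the ample line bundle
$L^n\otimes A$, where $n$ is large.\vskip 2mm

\textsc{Step 1.} We show that $H^j(Z,L)^K=H^j(U,L)^K$ for all $j$.

Identify rational weights and coweights of $T_K$ by a $W_K$-invariant
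inner product. For a $T_K$-fixed point $y$, let $l_y$ and $a_y$ be the
weights of the fibers of $L^{-1}$ and $A^{-1}$ at $y$. They take
finitely many values. For $z\in Z$, let $\Pi_z$ be the convex hull of
the points $nl_y+a_y$, where $y$ runs over the fixed points in
$\overline{T_Kz}$.

The complement of $U$ is the union of the connected Kempf--Ness strata
\cite{Ki}. Such a stratum $S$ comes with a rational coweight
$\beta\neq0$ and a component of the fixed locus of $\beta$. This
component contains a point $z\in S$ for which $\beta$ is the point of
$\Pi_z$ nearest to $0$, and $\Pi_z$ is perpendicular to $\beta$. Let $y$
be a fixed point in $\overline{T_Kz}$. Teleman's theorem
\cite[\S2]{Te} says that the cohomology of $L$ with supports in $S$ has
no $K$-invariants if $l_y\cdot\beta>0$, or if $l_y\cdot\beta=0$ and $S$
has positive codimension. We check this condition for every $S$.

The affine span of $\Pi_z$ is parallel to the annihilator of the Lie
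algebra $\mathfrak s$ of the stabilizer of $z$ in $T_K$. Hence
$\beta=nl'+a'$, where $l'$ and $a'$ are the orthogonal projections of
$l_y$ and $a_y$ to $\mathfrak s$. There are finitely many possible
triples $(\mathfrak s,l_y,a_y)$, and they do not depend on $n$. So for
large $n$,
$$l_y\cdot\beta=n\,l'\cdot l'+l'\cdot a'\geq0$$
on every stratum. Suppose that $S$ is open. Its general point is
semistable for $A$, because $A$ has a non-zero invariant section. The
Hilbert--Mumford criterion gives $a_y\cdot\beta\leq0$. Since
$(nl_y+a_y)\cdot\beta=\beta\cdot\beta>0$, we get $l_y\cdot\beta>0$, as
required.\vskip 2mm

\textsc{Step 2.} We may now assume that $U\neq\emptyset$. Suppose that
$f(z)$ is unstable in $\PP(V)$. After moving $z$ by $K$, the origin is
not in the convex hull of the $l_y$ with $y\in\overline{T_Kz}$. There
are finitely many such hulls, so $0\notin\Pi_z$ for large $n$,
independently of $z$. Thus $z\notin U$, and $f(U)$ consists of
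semistable points.

Since $f(Z)$ has a dense orbit, any two homogeneous invariants on $V$ of
positive degree which are non-zero on $f(Z)$ have proportional powers
there. Hence a single invariant section $\sigma$ of some $L^m$ $(m>0)$,
pulled back from $\PP(V)$, vanishes nowhere on $U$. Let
$$U'=\{\,t\in L|_U\,|\,t^m=\sigma\,\}.$$
This is a finite \'etale $K$-equivariant covering of $U$, and $L|_U$ is
an equivariant direct summand of the direct image of $\cO_{U'}$. The
covering is trivial over $F\cap U$. So each component of $U'$ is
dominated by $K\times(F\cap U)$, and is unirational.

The good quotient $Y=U'/\!/K$ is finite over the projective variety
$U/\!/K$. Its components are unirational, and they have rational
singularities by Boutot's theorem \cite{Bo}. Therefore
$H^j(U',\cO_{U'})^K=H^j(Y,\cO_Y)=0$ for $j>0$. Together with
\textsc{Step 1}, this proves the lemma. \qed

\begin{prop}\label{zeroone}
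Let $\bi$ be a reduced word for $w\in W$, and let $\nu\in P^+$. Then
$\Phi(\kappa_{w\nu})$ is $1$ if $\nu\in\Lambda(\bi)$, and $0$ otherwise.
Consequently,
\begin{equation}\label{functional}
\Phi(f)=\sum_{a\in\cA}(\hk_a,f)\qquad(f\in\Z[P]),
\end{equation}
where only finitely many terms are non-zero.
\end{prop}
\pf By Lemma \ref{fiber}(2), we may apply Lemma \ref{vanishing} to the
composite $Z_\bi\to G/B\to\PP(V(\nu))$. The first claim then follows
from \eqref{Euler} and Lemma \ref{sections}. It says that
$\Phi(\kappa_b)$ is $1$ if $-b\in\cA$, and $0$ otherwise. By Lemma
\ref{duality}, this is \eqref{functional} for $f=\kappa_b$, and these
elements form a basis. \qed

\subsection{The character of $\M$}
For $\beta\in P$, let $Q(\beta)$ be the multiplicity of the weight
$\beta|_{T_K}$ in $S(\fq)$.

\begin{thm}\label{Cauchy}
The set $\M$ contains exactly $Q(\beta)$ paths of weight $\beta$. That
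is,
$$\sum_{\beta\in P}Q(\beta)e^\beta=\sum_{a\in\cA}\hk_a.$$
\end{thm}
\pf Let $\hgt(\beta)$ be the pairing of $\beta$ with the sum of the
positive coroots. This sum is fixed by $\theta$, so $\hgt(\beta)$
depends only on $\beta|_{T_K}$. It is positive on the roots of $B_K$ and
on the weights of $\fq$.

If $a\in\cA$, then $\Phi(\kappa_{-a})\neq0$, so $\kappa_{-a}$ has a
weight of height at most $0$. Its lowest weight is $-a$, and hence
$\hgt(a)\geq0$. It follows that a given weight occurs in $\A(a)$ for
only finitely many $a\in\cA$. Thus both sides are well-defined series
supported in non-negative heights.

Multiply both sides by $\Delta$. On the right, the coefficient of
$e^\beta$ becomes $\Phi(e^{-\beta})$ by \eqref{functional}. On the left,
it becomes the coefficient of $e^{\beta}|_{T_K}$ in $\Delta_K$, because
$\mathfrak u=(\mathfrak u\cap\mathfrak k)\oplus\fq$. This is also
$\Phi(e^{-\beta})$. As $\Delta-1$ is supported in positive heights, the
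theorem follows by induction on the height. \qed

\begin{rem}{\rm
Let $G=K\times K$, with $\theta$ exchanging the factors. Then
$\Phi(\kappa^K_{-a}\otimes\kappa^K_{-b})=(\kappa^K_{-a},\kappa^K_{-b})_K$.
By Lemma \ref{duality}, $(a,b)\in\cA$ if and only if $\hk^K_a$ occurs in
$\kappa^K_{-b}$. For $K=GL_n$, Theorem \ref{Cauchy} becomes
$$\sum_{d\in\Z^n}x^dy^{-d}\prod_{i<j}\frac1{1-x_iy_j^{-1}}
=\sum_{b\in\Z^n}\kappa^K_b(x)\,\hk^K_{-b}(y).$$
This is the Laurent form of Lascoux's identity \cite{La}, which comes
from the Knuth correspondence for triangular matrices
(cf.~\cite{CK}). For a general pair we have not constructed a bijection
between $\M$ and the monomials, and none is needed below.}
\end{rem}

\section{Branching rule}
Let $G$ be semisimple and simply connected. Then $G^\theta$ is
connected, and every symmetric pair of complex semisimple Lie algebra
and fixed subalgebra arises in this way. We keep the torus $T$ of
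Section 3, but adapt the Borel subgroup to the given $K$-module.

\begin{lem}\label{choice}
Let $E$ be an irreducible $K$-module. There are a $\theta$-stable Borel
subgroup $B\supset T$ and a $B$-dominant weight $\mu\in P$ such that
$\mu|_{T_K}$ is the highest weight of $E$ with respect to $B_K$.
\end{lem}
\pf Extend an extremal weight of $E$ to $\mu_0\in P$. The subspace of
$P\otimes\mathbb R$ fixed by $\theta$ contains regular elements. So
$\mu_0+\theta\mu_0$ lies in the closure of a $\theta$-stable chamber,
and we let $B$ correspond to this chamber. Then $\theta$ permutes $I$,
and $\langle h_i,\mu_0\rangle+\langle h_{\theta i},\mu_0\rangle\geq0$
for all $i$. The differences $\omega_i-\omega_{\theta i}$ of fundamental
weights are trivial on $T_K$. Adding suitable multiples of them to
$\mu_0$, we obtain a dominant weight $\mu$. Its restriction is the
weight of a $B_K$-eigenvector in $V(\mu)$. So it is dominant for $K$,
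and is the highest weight of $E$. \qed

\begin{thm}\label{rule}
Let $E$, $B$ and $\mu$ be as in Lemma \ref{choice}, and define $\M$ with
respect to $B$. For every $\lambda\in P^+$, the multiplicity of $E$ in
$V(\lambda)$ is the number of highest weight elements of weight
$\lambda$ in $\mu\otimes\M$;
$$[V(\lambda):E]=\bigl|\{\,\eta\in\M\,|\,\text{$\eta$ is $\mu$-dominant
and $\mu+\wt(\eta)=\lambda$}\,\}\bigr|.$$
\end{thm}
\pf The restriction of $\chi_\lambda^*$ to $T_K$ is the sum of the
characters of the duals of the summands in \eqref{branching}. Hence
$[V(\lambda):E]=\Phi(e^\mu\chi^*_\lambda)$. By \eqref{functional}, this
equals
$$\sum_{a\in\cA}(e^\mu\hk_a,\chi_\lambda^*).$$
The term indexed by $a$ is the coefficient of $\chi_\lambda$ in
$\pi_{w_0}(e^\mu\hk_a)$. By \eqref{LR}, it is the number of
$\mu$-dominant paths of weight $\lambda-\mu$ in $\A(a)$. \qed
\vskip 2mm

By Littelmann's rule, the number of $\mu$-dominant paths of shape $\nu$
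and weight $\lambda-\mu$ is the multiplicity of $V(\nu)$ in
$V(\lambda)\otimes V(\mu)^*$. So Theorem \ref{rule} selects, by their
initial directions, a subset of the finitely many paths which describe
one tensor product.

\begin{ex}{\rm
(1) In Example \ref{SL3}, let $E=\C^3$, $\mu=\omega_1$ and
$\lambda=\omega_1+\omega_2$. There are three $\mu$-dominant paths of
weight $\omega_2$;
$$\begin{array}{c|c|c|c}
\text{shape} & a=\iota(\eta) & -a & a\in\cA\\ \hline
\omega_2 & \omega_2 & s_2s_1\omega_1 & \text{no}\\
2\omega_1 & s_1(2\omega_1) & s_2(2\omega_2) & \text{yes}\\
\omega_1+2\omega_2 & s_1s_2(\omega_1+2\omega_2) &
s_2(2\omega_1+\omega_2) & \text{no}
\end{array}$$
Thus $E$ occurs once in the adjoint representation.

(2) Let $(G,K)=(G_2,SO_4)$ with $\alpha_1$ short, and choose $B$ so that
both simple root spaces lie in $\fp$. The rules (b), (a), (a) give
$\Lambda(2,1,2)=\Z\omega_2$, so $\alpha_2=-s_2s_1s_2\omega_2\in\cA$.
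Consider the path of shape $\omega_2$ with velocity $\alpha_2$ on
$[0,\frac13]$ and $3\alpha_1+\alpha_2$ on $[\frac13,1]$. It is
$\omega_1$-dominant and has weight $\omega_1$. It accounts for the
natural representation of $SO_4$ in the $27$-dimensional module
$V(2\omega_1)$.}
\end{ex}

\begin{rem}{\rm
For $\mu=0$, only straight dominant paths occur, and the theorem says
that $V(\lambda)^K\neq0$ if and only if $\lambda\in\cA$. So $\cA\cap P^+$
is the monoid of the Cartan--Helgason theorem. For $G=K\times K$ and
$\mu=(\mu_1,0)$, we recover Littelmann's tensor product rule.}
\end{rem}

\section{Discrete series}
Let $G$ be simple and simply connected. Let $G_{\mathbb R}$ be a real
form of Hermitian type, with complexified Cartan involution $\theta$.
Then $T_K=T$, and $\fp=\fp^+\oplus\fp^-$, where $\fp^\pm$ are $K$-stable
abelian subalgebras. Every Borel subgroup $B\supset T$ is
$\theta$-stable. We put $\fq^\pm=\fq\cap\fp^\pm$.

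A discrete series representation $D$ of $G_{\mathbb R}$ has
Harish-Chandra parameter $\xi+\rho$ for some such $B$ and some
$\xi\in P^+$, where $\rho$ is half the sum of the positive roots. Its
lowest $K$-type has highest weight $\lambda=\xi+2\rho_n$, where
$2\rho_n$ is the sum of the roots of $\fq$. Let $E$ be an irreducible
$K$-module. Blattner's formula, proved by Hecht and Schmid \cite{HS},
can be written as
\begin{equation}\label{HS}
[D:E]=\sum_{d,d'\geq0}\bigl(e^\lambda\,\ch S^d(\fq^+)\,\ch E^*,\
\ch S^{d'}(\fq^-)\bigr)_K,
\end{equation}
with finitely many non-zero terms. Holomorphic and antiholomorphic
discrete series are the cases where one of $\fq^\pm$ is zero.

\subsection{Decomposition of $S(\fq^\pm)$}
With $\cA$ as in Definition \ref{defA}, set
$$\cA^\pm=\{\,a\in\cA\,|\,\langle\beta^\vee,a\rangle\geq0\text{ for all
roots $\beta$ of $\fp^\pm$}\,\},\qquad
\M^\pm=\bigsqcup_{a\in\cA^\pm}\A^K(a).$$
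Note that $\M^\pm$ consists of paths for the root system of $K$.

\begin{prop}\label{half}
We have $\ch S(\fq^\pm)=\ch\M^\pm$.
\end{prop}
\pf By symmetry, we consider only $\fq^+$. Let $c(a)$ be the coefficient
of $\hk^K_a$ in $\ch S(\fq^+)$. By Lemma \ref{duality},
$$c(a)=\sum_{d\geq 0}\bigl(\ch S^d(\fq^+),\kappa^K_{-a}\bigr)_K,$$
and the action of the center of $K$ shows that at most one $d$
contributes. Write $-a=u\nu'$, where $u\in W_K$ and $\nu'$ is dominant
for $K$.\vskip 2mm

\textsc{Step 1.} Let $B'=vBv^{-1}$ $(v\in W)$ be the Borel subgroup with
Lie algebra ${\rm Lie}\,B_K\oplus\fp^-$, and let $\bi$ be a reduced word
for $v$. The simple roots of $K$ are simple for $B'$. So a reduced word
for $u$ in $W_K$ gives a word $\bj$ in $I$ with product $v^{-1}uv$. The
positive roots which are not roots of $uB'u^{-1}$ are the $\ell(v)$
roots of $\fq^+$ together with $\ell_K(u)$ roots of $K$. Hence $\bi\bj$
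is a reduced word for $uv$.

Put $\nu=v^{-1}\nu'$, so that $-a=uv\nu$. The roots of $\fp^+$ are
permuted by $W_K$. So the inequalities in the definition of $\cA^+$ hold
exactly when $\nu$ is dominant. By Proposition \ref{zeroone},
\begin{equation}\label{Aplus}
a\in\cA^+\quad\Longleftrightarrow\quad\nu\in P^+\cap\Lambda(\bi\bj).
\end{equation}

\textsc{Step 2.} The map $(X,kB_K)\mapsto\exp(X)kvB$ is a
$K$-equivariant open embedding of $\fp^+\times K/B_K$ into $G/B$. It
identifies $\fq^+\times\{B_K\}$ with the Schubert cell $BvB/B$, and
$L_\nu$ with the pull-back of $L^K_{\nu'}$. Let
$Z^\circ\subset Z_{\bi\bj}$ be the open subset where $x_0$ and
$x_{\ell(v)}$ are in relative position $v$. Then
$$Z^\circ=K\times_{B_K}(\fq^+\times Y),$$
where $Y$ is the Bott--Samelson variety of $K$ for the chosen word of
$u$. The map $p:Z^\circ\to\fp^+\times K/B_K$ is proper. Therefore
$Z^\circ$ contains the variety $F$ of Lemma \ref{fiber} for $\bi\bj$,
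and hence also $KF$.

Consider the other compactification
$$\overline Z=K\times_{B_K}\bigl(\PP(\fq^+\oplus\C)\times Y\bigr)$$
of $Z^\circ$. Let $\overline L$ be the pull-back of
$\cO(d)\boxtimes L^K_{\nu'}$ from $\PP(\fp^+\oplus\C)\times K/B_K$. For
large $d$, the argument for \eqref{Euler} gives
$c(a)=\sum_j(-1)^j\dim H^j(\overline Z,\overline L)^K$. Lemma
\ref{vanishing} applies to $\overline Z$, $\overline L$ and $F$. The
sections of $\overline L$ are the sections of $p^*L_\nu$ on $Z^\circ$ of
degree at most $d$ along $\fq^+$. Letting $d$ grow, we get
$$c(a)=\dim H^0(Z^\circ,p^*L_\nu)^K.$$

\textsc{Step 3.} By Lemma \ref{sections}, $c(a)$ is $0$ or $1$ for every
$a$. It is $0$ if $\nu\notin\Lambda(\bi\bj)$, and it is $1$ if
$\nu\in P^+\cap\Lambda(\bi\bj)$. Suppose that $c(a)=1$. As no
coefficient is negative, $a$ is a weight of $S(\fq^+)$. Any two roots of
the abelian algebra $\fp^+$ have non-negative inner product. So
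$\langle\beta^\vee,a\rangle\geq0$ for all roots $\beta$ of $\fp^+$, and
$\nu$ is dominant. By \eqref{Aplus}, we conclude that $c(a)=1$ if and
only if $a\in\cA^+$. \qed\vskip 2mm

For $SU(p,q)$, $Sp(2n,\mathbb R)$ and $SO^*(2n)$, the spaces $\fq^\pm$
consist of the arbitrary, symmetric and skew-symmetric matrices,
respectively, which are supported on a Young diagram. The first case is
the setting of \cite{La,FKM}.

\subsection{Multiplicities of $K$-types}
Let $\B^K(E^*)$ be the crystal of paths of the dual of $E$.

\begin{lem}\label{sumDem}
The set $\lambda\otimes\M^+\otimes\B^K(E^*)$ is a sum of Demazure
crystals for $K$.
\end{lem}
\pf In this proof, $\alpha_i,h_i,s_i,e_i$ refer to $K$. Since $\fq^\pm$
is $B_K$-stable, its roots form upper segments of $\alpha_i$-strings in
$\fp^\pm$. So their sum pairs non-negatively with $h_i$, and the pairing
is zero only if the set of these roots is $s_i$-stable. Also
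$\langle h_i,\xi\rangle\geq0$. Hence, if $\langle h_i,\lambda\rangle=0$,
then $\ch S(\fq^+)$ is fixed by $\pi_i$. In this case $\cA^+$ is
$s_i$-stable, by Proposition \ref{half} and \eqref{piatom}.

Let $\eta\in\B^K(\nu)$, and suppose that $e_i(\lambda\otimes\eta)\neq0$.
Then $e_i(\lambda\otimes\eta)=\lambda\otimes e_i\eta$, and
$e_i^{\,k+1}\eta\neq0$ for $k=\langle h_i,\lambda\rangle$. By Theorem
\ref{known}(1), the initial directions of $\eta$ and $e_i\eta$ are equal
if $k>0$, and differ at most by $s_i$ if $k=0$. In both cases,
$\eta\in\M^+$ if and only if $e_i\eta\in\M^+$.

Every element of a Demazure crystal is joined to its highest weight
element by raising operators. So $\lambda\otimes\M^+$ is a union of
components of the sets $\lambda\otimes\B^K(\nu)$. The lemma now follows
from the two statements of Theorem \ref{known}(2). \qed

\begin{thm}\label{Blattner}
The multiplicity of $E$ in the discrete series representation $D$ is the
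number of components of $\lambda\otimes\M^+\otimes\B^K(E^*)$ whose
lowest weight belongs to $-\cA^-$.
\end{thm}
\pf The center of $K$ grades $\M^\pm$, and Proposition \ref{half} holds
degree by degree. By Lemma \ref{sumDem}, we have
$$e^\lambda\,\ch S^d(\fq^+)\,\ch E^*=\sum_{\mathbf C}
\kappa^K_{b(\mathbf C)},$$
where $\mathbf C$ runs over the components coming from the degree $d$
part of $\M^+$, and $b(\mathbf C)$ is the lowest weight of $\mathbf C$.
Also, $\ch S^{d'}(\fq^-)$ is the sum of $\hk^K_a$ over the elements
$a\in\cA^-$ of degree $d'$. We substitute both expansions into
\eqref{HS}. By Lemma \ref{duality}, a pair $(\mathbf C,a)$ contributes
$1$ if $b(\mathbf C)=-a$, and $0$ otherwise. \qed

\begin{ex}{\rm
Let $G_{\mathbb R}=Sp(4,\mathbb R)$, so that $K=GL_2$. Choose $B$ with
simple roots $(1,1)$ and $(0,-2)$. The roots of $\fq^+$ are $(2,0)$ and
$(1,1)$, and the root of $\fq^-$ is $(0,-2)$. We get
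$$\cA^+=\{\,(a,b)\,|\,a\geq b\geq0,\ a\equiv b\!\!\pmod 2\,\},\qquad
\cA^-=\{\,(0,-2c)\,|\,c\geq0\,\},$$
and $\M^+$ consists of straight dominant paths. Let $E$ have highest
weight $(\mu_1,\mu_2)$. A component of
$\lambda\otimes(a,b)\otimes\B^K(E^*)$ has antidominant lowest weight
only if this weight is $\lambda+(a,b)-(\mu_1,\mu_2)$. So $[D:E]$ is the
number of $(a,b)\in\cA^+$ with $\lambda_1+a=\mu_1$ and
$\lambda_2+b-\mu_2\in2\Z_{\geq0}$.}
\end{ex}

\end{document}
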